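\documentclass{amsart}

\usepackage{amssymb, amsthm}

\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem*{Notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\QZ}{\Q_{p} / \Z_{p}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\tame}{\mathrm{t}}
\newcommand{\tensor}{\otimes}
\newcommand{\isomto}{\overset{\sim}{\to}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

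\title[Galois groups of local fields]
{Absolute Galois groups of local fields with perfect residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a complete discrete valuation field of characteristic zero
with perfect residue field $k$ of odd characteristic $p$.
Jannsen and Wingberg determined the absolute Galois group of $K$ for finite $k$.
We treat arbitrary $k$.
Regarded as a functor in the residue field,
the group is classified by the absolute ramification index and
the action on the $p$-power roots of unity in the maximal tame extension.
For countably infinite $k$,
the profinite group by itself does not even remember the ramification index,
and we give a presentation of its maximal pro-$p$ quotient when $\mu_{p} \subset K$.
The main tool is duality for sheaves on the category of fields.
\end{abstract}

\maketitle

\tableofcontents


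\section{Introduction}

\subsection{Aim of the paper}

Let $K$ be a complete discrete valuation field of characteristic $0$
whose residue field $k$ is perfect of characteristic $p > 2$.
For finite $k$, the structure of the absolute Galois group $G_{K}$ is known.
Demushkin (\cite{Dem61}; see also \cite{Lab67}) gave a presentation of
the maximal pro-$p$ quotient $G_{K}(p)$.
Jannsen and Wingberg (\cite{JW82}), following work of Yakovlev and Koch,
gave one of the whole group.
These results rest on local Tate duality.

For infinite $k$, the group $H^{2}(G_{K}, \mu_{p}) \cong k / \wp k$ can be infinite,
and Tate duality fails.
If $\mu_{p} \subset K$ and $k / \wp k$ has dimension at most one,
then $G_{K}(p)$ is free or a Demushkin group of infinite rank;
those of countable rank were classified by Labute (\cite{Lab66}).
Anabelian properties of $G_{K}$ are studied for example in \cite{Mur22}.
We know of no earlier structure theorem for general $k$.

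The substitute for Tate duality is the theory of Serre (\cite{Ser61}) and B\'egueri (\cite{Beg81}),
in which cohomology groups of $K$ become algebraic groups over $k$.
Suzuki (\cite{Suz22}) showed that this algebraic structure, with all its Ext groups,
is already visible in the way cohomology depends on the residue \emph{field}.
In this paper, we apply this point of view to the Galois group itself,
and show that the duality determines the group.


\subsection{Main results}

Let $e$ be the absolute ramification index of $K$,
$K^{\tame}$ the maximal tame extension and $T_{K} = \Gal(K^{\tame} / K)$.
Let $q \ge p$ be the number of $p$-power roots of unity in $K^{\tame}$,
and $\alpha \colon T_{K} \to (\Z / q \Z)^{\times}$ the action on them.
A prime element $\pi$ with compatible roots of order prime to $p$
gives $T_{K} = I \rtimes G_{k}$, where $I = \varprojlim_{p \nmid n} \mu_{n}$.
On $I$, the character $\alpha$ is the $e$-th power of the projection to $\mu_{p - 1}$.
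Hence the restriction $\alpha_{\pi}$ of $\alpha$ to $G_{k}$ has a well-defined class
\[
  [\alpha] \in \Hom(G_{k}, (\Z / q \Z)^{\times}) / \Hom(G_{k}, \mu_{p - 1})^{e}.
\]

Now we let the residue field vary.
Fix an algebraically closed field $\Omega$ of countably infinite transcendence degree over $k$
and put $\Delta = \Aut(\Omega / k)$.
For a finitely generated perfect field $k \subset k' \subset \Omega$,
put $\bK(k') = K \tensor_{W(k)} W(k')$.
The union $M$ of these fields is a henselian discrete valuation field
with residue field $\Omega$, on which $\Delta$ acts.
The \emph{universal Galois group} $\bG_{K}$ is the group of automorphisms of
an algebraic closure $\bar{M}$ that extend elements of $\Delta$,
with the topology of pointwise convergence.
It sits in an exact sequence
\[
  1 \to G_{M} \to \bG_{K} \to \Delta \to 1.
\]

\begin{MainThm} \label{thm: A}
Let $K$ and $K'$ have the same residue field $k$.
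Then $\bG_{K}$ and $\bG_{K'}$ are isomorphic over $\Delta$ if and only if
\[
  (e, q, [\alpha]) = (e', q', [\alpha']).
\]
In this case $G_{K} \cong G_{K'}$.
More precisely, there are isomorphisms $G_{\bK(k')} \cong G_{\bK'(k')}$
compatible with all inclusions between the fields $k'$.
A triple $(e, q, [\alpha])$ occurs if and only if $q / p$ divides $e$.
\end{MainThm}

Thus the Galois theory of $K$ has no continuous moduli beyond the character $\alpha$,
even when all residue extensions are taken into account.
The number $e$ enters as the dimension of an algebraic group.
If we keep only the profinite group, this dimension is lost:

\begin{MainThm} \label{thm: B}
Let $K$ and $K'$ have countably infinite residue fields, not necessarily isomorphic,
and assume $q = q'$.
Then every isomorphism $T_{K} \cong T_{K'}$ that carries $\alpha$ to $\alpha'$
lifts to an isomorphism $G_{K} \cong G_{K'}$.
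\end{MainThm}

In fact we characterize $G_{K}$ among the extensions of $T_{K}$ by two cohomological properties
(Theorem \ref{thm: uniqueness}).
Here are two examples.
Let $k$ be countably infinite and $K_{0} = W(k)[1 / p]$.
For every $n \equiv 1 \bmod (p - 1)$,
the group $G_{K_{0}}$ is isomorphic to its open subgroup $G_{K_{0}(p^{1 / n})}$.
Next let $k$ be the perfection of the function field of a curve over $\bar{\F}_{p}$.
Then $G_{k}$ is free of countable rank (\cite{Har95}, \cite{Pop95}),
so $G_{K_{0}}$ does not depend on the curve.

The characterization also gives an analogue of Demushkin's presentation.
Assume $\mu_{p} \subset K$.
Let $(\sigma_{i})_{i \in J}$ be a basis of the free pro-$p$ group $G_{k}(p)$,
so that $\# J = \dim k / \wp k$.
If $J$ is empty, then $G_{K}(p)$ is free.
Otherwise, lift $\alpha$ to a character $G_{k}(p) \to \Z_{p}^{\times}$
and let $a_{i}$ be its value at $\sigma_{i}$.
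Let $\Gamma$ be the abstract group generated by the $\sigma_{i}$
and $\mathcal{W}$ the set of finite words in the alphabet $J \times \Gamma$.
Put $n_{w} = 1 + q$ for the empty word $w$ and $n_{w} = 1$ for the others.

\begin{MainThm} \label{thm: C}
Assume that $k$ is countably infinite, $\mu_{p} \subset K$ and $J \ne \emptyset$.
Then $G_{K}(p)$ is the pro-$p$ group with generators
$y$, $\sigma_{i}$ $(i \in J)$, $x_{w}$ $(w \in \mathcal{W})$ converging to $1$
and one relation for each $i \in J$:
\[
  \sigma_{i} y \sigma_{i}^{-1}
  =
  y^{a_{i}}
  \prod_{\gamma \in \Gamma,\, w \in \mathcal{W}}
    (\gamma x_{w} \gamma^{-1}) \, x_{(i, \gamma) w} \,
    (\gamma x_{w} \gamma^{-1})^{-1} \, x_{(i, \gamma) w}^{- n_{w}}.
\]
The product is taken along any enumeration of $\Gamma \times \mathcal{W}$.
\end{MainThm}

We do not treat $p = 2$.
For the full group $G_{K}$ we give a characterization but not a presentation,
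and we do not know whether $G_{K}$ can detect $e$ when $k$ is uncountable.


\subsection{Organization}

Theorem \ref{thm: A} is proved in Section \ref{sec: universal}.
We put the Hilbert symbol into a normal form,
and then lift an isomorphism of Hilbert symbols through a central series of wild inertia.
Each obstruction is removed by correcting the previous step.
This pattern comes from the finite residue field case
(\cite{Lab67}, \cite{Win82}, \cite{Win01}).
For it to work, every obstruction has to be a cup product.
Over one infinite field there is no reason for this.
But an obstruction that is natural in the residue field
lies in an Ext group of sheaves on fields, and there duality applies.

The vanishing theorem for Ext groups needed in this argument is proved in Section \ref{sec: Ext}.
It extends Suzuki's comparison theorem from the additive group to polynomial functors of it.
One step is a variant of the injectivity of Frobenius-localized symmetric powers (\cite{Kuh94}),
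and follows the idea of Campbell and Selick (\cite{CS90}) of restricting to a large finite field.
Theorems \ref{thm: B} and \ref{thm: C} are proved in Section \ref{sec: countable}
by a back-and-forth argument of the kind introduced by Iwasawa (\cite{Iwa53}).

\begin{Notation}
The prime $p$ is odd and $\wp(x) = x^{p} - x$.
Finite generation of perfect fields is meant up to perfection.
We write $\mu = \mu_{p^{\infty}}$, $\chi$ for the cyclotomic character,
and $N(j) = N \tensor \mu_{p}^{\tensor j}$ if $p N = 0$.
In all our topological groups, open subgroups form a neighborhood base of $1$.
Subgroups generated by subsets of profinite groups are closed.
All modules are smooth, that is, have open stabilizers.
We write $\Ext_{G}$ for Ext of $G$-modules
and $\Ext_{G / p}$ for Ext in the category of $G$-modules killed by $p$.
If $p N = 0$ and $D$ is divisible, then $\Ext_{G}^{i}(N, D) = \Ext_{G / p}^{i}(N, D[p])$.
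A \emph{polynomial functor} of degree $\le n$ is an endofunctor $\Phi$ of
finite-dimensional $\F_{p}$-vector spaces such that
the maps $f \mapsto \Phi(f)$ have vanishing $(n + 1)$-fold differences.
We extend it to all vector spaces by direct limits.
\end{Notation}


\section{The universal Galois group} \label{sec: universal}

\subsection{Smooth modules}

Put $\bG = \bG_{K}$.
For a finite extension $L \subset \bar{M}$ of some $\bK(k')$,
the subgroup $\bG_{L}$ fixing $L$ is the universal Galois group of $L$.
These subgroups form a neighborhood base.
Let $P = \Gal(\bar{M} / M^{\tame})$ be the wild inertia group,
which is a free pro-$p$ group.
The choice of $\pi$ and its roots identifies $\bT = \bG / P$ with $I \rtimes \Delta$.

\begin{Prop} \label{prop: completion}
The groups $G_{k}$ and $G_{K}$ are the completions of $\Delta$ and $\bG$
with respect to open normal subgroups of finite index.
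\end{Prop}

\begin{proof}
An open normal subgroup of $\Aut(\Omega / \bar{k})$ contains $\Aut(\Omega / k')$
for some finitely generated $k' / \bar{k}$ and for all its conjugates.
Given $\sigma \in \Aut(\Omega / \bar{k})$ and a finitely generated $k_{1} / \bar{k}$,
some conjugate of $k'$ is linearly disjoint from $k_{1} \sigma(k_{1})$ over $\bar{k}$.
Then some automorphism fixes this conjugate and agrees with $\sigma$ on $k_{1}$.
Hence the subgroup is dense, so it is everything.
This settles $\Delta$.

The image of $\bG$ in $G_{K}$ is dense.
Let $\rho \colon \bG \to F$ be continuous with $F$ finite.
We have to show that $\rho(\bG_{L}) = 1$ for some finite $L / K$.
After extending $K$, we may assume that $\mu_{p} \subset K$ and $\rho(\bG_{L}) = F$ for all such $L$.
The case of $\Delta$ then gives $\rho(G_{M L}) = F$ for all $L$.
In particular $F$ is solvable.
If $F \ne 1$, we obtain a character of $\bG$ of prime order $l$
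that is non-trivial on every $G_{M L}$.
Tame extensions of $M$ come from $K$, so $l = p$,
and the character gives an element of $(M^{\times} / p)^{\Delta}$.
The unit filtration of $M^{\times} / p$ is finite,
with graded pieces $\F_{p}$ and copies of $\Omega$.
As $\Omega^{\Delta} = k$, our element comes from $K^{\times}$.
This is a contradiction.
\end{proof}

If $A$ is a profinite normal subgroup of $G$, $N$ a $G / A$-module and $Q$ a $G$-module, then
\[
  R \Hom_{G}(N, Q) = R \Hom_{G / A}(N, R \Gamma(A, Q)),
\]
and $R \Gamma(A, Q)$ computes the usual continuous cohomology.
For the latter, note that an injective module is a summand of
a module $\bigcup_{U} \mathrm{Map}(G / U, D)$.
Here $U$ may run through the open subgroups normalized by $A$,
and $A / (A \cap U)$ acts freely on $G / U$ from the right.
So injectives are $A$-acyclic.

Let $v \colon M^{\tame \times} \to \Z_{(p)}$ be the valuation with $v(\pi) = 1$.
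For $r \in \Z_{(p)}$, its graded piece $L^{r} = \Omega \pi^{r}$ is a $\bT$-module,
which we call a \emph{line}.
Put $e_{1} = p e / (p - 1)$.
Sending $(\zeta_{p} - 1)^{p}$ to $1 \tensor \zeta_{p}$ gives
an isomorphism $\varepsilon \colon L^{e_{1}} \isomto \Omega(1)$.
Let $\partial \in \Ext_{\bT / p}^{1}(\Omega(1), \mu_{p})$ be the Artin-Schreier class.
The following will be proved in Section \ref{sec: Ext}.

\begin{Thm} \label{thm: Ext}
We have $\Hom_{\Delta}(\Omega, \Omega) = k[F^{\pm 1}]$, where $F$ is the Frobenius.
For any polynomial functor $\Phi$ and $i \ge 1$, we have
$\Ext_{\Delta / p}^{i}(\Phi(\Omega), \Omega) = 0$.
\end{Thm}

\begin{Cor} \label{cor: Ext} \leavevmode
\begin{enumerate}
\item
Let $Y$ be a direct sum of lines and of finitely many twists of $\F_{p}$,
and let $N$ be a twist of $\Phi(Y)$ for a polynomial functor $\Phi$.
Then $\Ext_{\bT / p}^{i}(N, L^{r}) = 0$ for $i \ge 1$
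and $\Ext_{\bT / p}^{i}(N, \F_{p}) = 0$ for $i \ge 2$.
\item
For any $\bT$-module $N$ killed by $p$,
multiplication followed by $\partial \circ \varepsilon$ induces
\[
  \Ext_{\bT / p}^{i}(N, L^{e_{1} - r}) \isomto \Ext_{\bT / p}^{i + 1}(N \tensor L^{r}, \mu_{p})
  \qquad (i \in \Z).
\]
\end{enumerate}
\end{Cor}

\begin{proof}
(1)
The module $\Phi(Y)$ is the direct sum of its cross effects,
each of which is a summand of the value of $\Phi$ on a finite subsum.
So we may assume that the sum is finite.
Take a finite tame Galois extension $L / K$ over which all lines involved become $\Omega$
and $\mu_{p}$ becomes constant.
Its residue field $k_{L}$ contains an element whose conjugates under $\Gal(L / K)$ add up to $1$.
Hence $L^{r}$ is a summand of the module induced from its restriction to $\bT_{L} = \bG_{L} / P$,
and we may replace $\bT$ by $\bT_{L}$.
The inertia subgroup of $\bT_{L}$ has order prime to $p$ and acts trivially.
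So Theorem \ref{thm: Ext} over $k_{L}$ applies to
a functor $W \mapsto \Phi(W^{m} \oplus \F_{p}^{n})$ and gives the first vanishing.
The second follows by the Artin-Schreier sequence.

(2)
The functor $\tensor L^{r}$ is exact.
The derived functors of its right adjoint are $\varinjlim_{U} \Ext_{U / p}^{i}(L^{r}, \,\cdot\,)$,
with $U$ running through open subgroups.
For $U = n I \rtimes \Aut(\Omega / k')$ small enough,
Theorem \ref{thm: Ext} shows that $\Ext_{U / p}^{\ast}(L^{r}, \mu_{p})$ is the cohomology of
$F - 1$ acting on $k'[F^{\pm 1}]$ from the left.
This is $k'$ in degree $1$, represented by the constants.
\end{proof}


\subsection{The Hilbert symbol} \label{sec: symbol}

We have $H^{1}(P, \mu) = M^{\tame \times} \tensor \QZ$ and $H^{2}(P, \mu) = 0$.
So $v$ defines \emph{trace maps}
\[
  \tr \colon R \Gamma(P, \mu) \to \QZ[-1],
  \qquad
  \tr \colon R \Gamma(P, \mu_{p}) \to \F_{p}[-1].
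\]
Put $H = H^{1}(P, \mu_{p})$, $E = \Ker(v \colon H \to \F_{p})$ and
\[
  \Sigma = \{ r \in \Z_{(p)}^{\times} \mid 0 < r < e_{1} \}.
\]

\begin{Lem} \label{lem: lines}
There is an isomorphism $E \cong \bigoplus_{r \in \Sigma} L^{r}$ of $\bT$-modules
that splits the unit filtration.
\end{Lem}

\begin{proof}
By the behavior of $p$-th powers on units (\cite[I, \S 5]{FV02}),
the map $1 - X \mapsto X$ identifies the $r$-th graded piece of $E$ with $L^{r}$ for $r \in \Sigma$,
and the other pieces vanish.
Any $\bT$-module $N$ killed by $p$ is a direct sum $\bigoplus_{p \nmid n} N_{[n]}$,
where $I$ acts on $N_{[n]}$ through characters of exact order $n$.
The module $E_{[n]}$ has a finite filtration by the $L^{r}$ with $r \in \Sigma$ of denominator $n$.
It splits by Corollary \ref{cor: Ext} (1).
\end{proof}

By Corollary \ref{cor: Ext} (1),
the inclusion $E \subset H$ comes from a class $u_{E} \in \Ext_{\bG / p}^{1}(E, \mu_{p})$,
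unique up to $\Ext_{\bT / p}^{1}(E, \mu_{p})$.
If a class $\delta$ is inflated from $\bT$ and $x$ has degree one, then
\begin{equation} \label{eq: projection}
  \tr(\delta \cup x) = \pm \, \delta \tensor v(x).
\end{equation}
Hence the skew-symmetric class
\[
  c = \tr(u_{E} \cup u_{E}) \in \Ext_{\bT / p}^{1}(E \tensor E, \mu_{p})
\]
does not depend on $u_{E}$.
We call it the \emph{Hilbert symbol}.

Since $\mathrm{cd}_{p} \, T_{K} \le 1$, we can lift $\alpha$ to
$\tilde{\alpha} \colon T_{K} \to \Z_{p}^{\times}$.
Write $\chi = \tilde{\alpha} \cdot (1 + q)^{\lambda}$ with $\lambda \colon G_{K} \to \Z_{p}$.
Let $z \in H(-1)$ be the restriction of $\bar{\lambda} = \lambda \bmod p$ to $P$.
It cuts out $M^{\tame}(\zeta_{q}^{1 / p})$,
so it is a non-zero invariant element of $E(-1)$.

\begin{Lem} \label{lem: splitting}
There are a decomposition $H = \F_{p} \oplus E$ and
a class $u \in \Ext_{\bG / p}^{1}(H, \mu_{p})$ inducing the identity of $H$
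such that $\tr(u \cup u)$ is the pullback of $c$ and $z^{\ast} u = \bar{\lambda}$.
\end{Lem}

\begin{proof}
The character $\bar{\lambda}$ defines a totally ramified extension of $K$ of degree $p$.
Let $w \in H^{1}(\bG, \mu_{p})$ be the Kummer class of the norm of one of its prime elements.
Then $v(w) = 1$ and $\bar{\lambda} \cup w = 0$.
By \eqref{eq: projection}, there is a unique $u_{E}$ with $\tr(u_{E} \cup w) = 0$.
Put $u = (w, u_{E})$.
Since $w \cup w = 0$, the first property holds.
The class $z^{\ast} u - \bar{\lambda}$ is inflated from $\bT$,
and its product with $w$ has trace zero.
So it vanishes by \eqref{eq: projection}.
\end{proof}

\begin{Prop} \label{prop: normal form}
The pair $(E, c)$ is isomorphic to $(\bigoplus_{r \in \Sigma} L^{r}, \partial \circ b)$,
where $b$ is the $\Omega$-bilinear form with values in $\Omega(1)$ given,
up to an overall sign, by
\[
  b(x, y) = r \, \varepsilon(x y) \qquad (x \in L^{r},\ y \in L^{e_{1} - r})
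\]
and by zero on all other pairs of lines.
For any $\bT$-module $N$ killed by $p$, the class $c$ induces
$\Ext_{\bT / p}^{i}(N, E) \isomto \Ext_{\bT / p}^{i + 1}(N \tensor E, \mu_{p})$.
\end{Prop}

\begin{proof}
Identify $E$ with $\bigoplus L^{r}$ by Lemma \ref{lem: lines}.
Since $e_{1} \in p \Z_{(p)}$, the set $\Sigma$ is stable under $r \mapsto e_{1} - r$,
and $b$ is alternating and non-degenerate.
The last assertion holds for $c_{0} = \partial \circ b$ by Corollary \ref{cor: Ext} (2),
because only finitely many $r$ contribute for each $N_{[n]}$.
It remains to compare $c$ with $c_{0}$.

We claim that they agree on $L^{r} \tensor L^{r'}$ if $r + r' \ge e_{1}$.
Let $L = \bK(k')(\pi^{1 / n})$ contain $\mu_{p}$,
and let $x \in L^{r}$ and $y \in L^{r'}$ be non-zero and fixed by $\bG_{L}$.
By induction along the filtration,
they are the classes of units $1 - X$ and $1 - Y$ of $L$,
where $X$ and $Y$ have leading terms $x$ and $y$.
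Put $Z = 1 - X Y$.
The Steinberg relation for $(1 - X) / Z + X (1 - Y) / Z = 1$ reads
\[
  (1 - X, 1 - Y) = (1 - X, Z) + (Z, X) + (Z, 1 - Y)
  \quad \text{in } H^{2}(\bG_{L}, \mu_{p}^{\tensor 2}).
\]
The Kummer class of $Z$ is inflated from $\bT_{L} = \bG_{L} / P$.
It is zero if $r + r' > e_{1}$.
It is $- \partial \varepsilon(x y)$ if $r + r' = e_{1}$, since
$(1 + (\zeta_{p} - 1) t)^{p} \equiv 1 + (\zeta_{p} - 1)^{p} \wp(t)$ up to higher terms.
By \eqref{eq: projection}, only $(Z, X)$ contributes to the trace.
So $c$ and $c_{0}$ have the same pullback along $x \tensor y$ to $H^{1}(\bT_{L}, \mu_{p})$,
for a suitable sign of $b$.
By Corollary \ref{cor: Ext} (2), their difference on $L^{r} \tensor L^{r'}$
comes from a morphism $f \colon L^{r} \to L^{e_{1} - r'}$,
and its pullback is $\partial \varepsilon(f(x) y)$.
Let $x$ be defined over $k_{1}$,
and take $y = t \pi^{r'}$ with $t$ transcendental over $k_{1}$
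and $k'$ the perfection of $k_{1}(t)$.
For $a \in k_{1}^{\times}$ we have $a t \notin \wp k'$.
Hence $f(x) = 0$, and the claim follows.

Therefore $c = c_{0}((1 + \nu) \,\cdot\,, \,\cdot\,)$ for an endomorphism $\nu$ of $E$
with $\nu(L^{r}) \subset \bigoplus_{r' > r} L^{r'}$.
It is nilpotent on each $E_{[n]}$.
Since $c$ and $c_{0}$ are both skew-symmetric, $\nu$ is self-adjoint for $c_{0}$.
The automorphism $g = (1 + \nu)^{1 / 2}$, defined by the binomial series,
satisfies $c = c_{0}(g \,\cdot\,, g \,\cdot\,)$.
\end{proof}


\subsection{Duality and obstructions}

The following is a version of the duality theorem of \cite{Suz22}
in which the coefficients are allowed to vary with the residue field.

\begin{Prop} \label{prop: duality}
For any $p$-primary torsion $\bG$-module $Q$, the trace map induces
\[
  R \Hom_{\bG}(Q, \mu) \isomto R \Hom_{\bT}(R \Gamma(P, Q), \QZ[-1]).
\]
In particular, the resulting map
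\[
  \tr_{Q} \colon \Ext_{\bG}^{2}(Q, \mu) \to \Ext_{\bT}^{1}(Q^{P}, \QZ)
\]
is injective if $\Ext_{\bT}^{2}(H^{1}(P, Q), \QZ) = 0$.
\end{Prop}

\begin{proof}
The socle filtration of $Q$ as a $P$-module is exhaustive and $\bG$-stable,
and both sides turn direct sums into products.
So we may assume that $p Q = 0$ and $P$ acts trivially.
Put $C = R \Gamma(P, \mu_{p})$.
The morphism is then
$R \Hom_{\bT / p}(Q, C) \to R \Hom_{\bT / p}(Q \tensor C, \mu_{p}[-1])$,
given by the cup product and the trace.
The class $u$ splits $C$ as $\mu_{p} \oplus \F_{p}[-1] \oplus E[-1]$.
By Lemma \ref{lem: splitting}, the pairing is the orthogonal sum of
the tautological pairing between $\mu_{p}$ and $\F_{p}[-1]$ and the form $c$.
Now apply Proposition \ref{prop: normal form}.
\end{proof}

Let $1 \to A \to \tilde{G} \to G \to 1$ be an extension of topological groups with $A$ abelian pro-$p$,
and let $G$ act on $\mu$.
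Put $Q = \Hom(A, \mu) = H^{1}(A, \mu)$.
In the exact sequence
\[
  \Ext_{\tilde{G}}^{1}(Q, \mu) \to \Hom_{G}(Q, H^{1}(A, \mu))
  \to \Ext_{G}^{2}(Q, \mu) \to \Ext_{\tilde{G}}^{2}(Q, \mu),
\]
we call the image $o \in \Ext_{G}^{2}(Q, \mu)$ of the identity the \emph{obstruction class}.
It is compatible with pullback in $G$ and with passage to quotients of $A$.

\begin{Lem} \label{lem: obstruction}
The extension splits continuously if and only if $o = 0$.
\end{Lem}

\begin{proof}
If it splits, the last map above is injective, so $o = 0$.
If $o = 0$, there is an extension $0 \to \mu \to Y \to Q \to 0$ of $\tilde{G}$-modules
on which $A$ acts by the tautological pairing.
Since $\mu$ is divisible, it has an additive section $s$.
The group $A = \Hom(Q, \mu)$ acts simply transitively on such sections.
Write $g s = a(g) s$ with $a(g) \in A$ for $g \in \tilde{G}$.
The map $a$ is continuous as $Y$ is smooth.
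Then $g \mapsto a(g)^{-1} g$ induces a continuous splitting, onto the stabilizer of $s$.
\end{proof}


\subsection{Lifting isomorphisms of Hilbert symbols}

In this subsection, $K'$ is a second field with the same $k$ and $q$.
We assume that prime elements have been chosen so that $\alpha = \alpha'$ on $\bT = I \rtimes \Delta$.
We use the same $\tilde{\alpha}$ for both fields and identify their groups $\mu$.

\begin{Thm} \label{thm: lifting}
Any isomorphism $(E, c, z) \cong (E', c', z')$ over $\bT$
is induced by an isomorphism $\bG \cong \bG'$ over $\bT$ compatible with $\chi$.
\end{Thm}

We first note that a continuous bijective homomorphism $\varphi \colon \bG \to \bG'$ over $\bT$ is open.
Indeed, given an open subgroup $U$,
take an open subgroup $U'$ with $\varphi^{-1}(U') \cap P \subset U$ by compactness,
and replace $U$ by $U \cap \varphi^{-1}(U')$.
Then $\varphi(U) = U' \cap \varphi(U P)$ is open.
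The same holds for any two extensions of $\bT$ by profinite groups.

Identify $H = \F_{p} \oplus E$ with $H'$.
Put
\[
  B = \{ (x, n) \in \Hom(H, \mu_{p}) \times \Z_{p} \mid z(x) = n \bmod p \},
  \qquad \bB = B \rtimes \bT.
\]
The class $u$ is given by a continuous cocycle $\bG \to \Hom(H, \mu_{p})$.
Together with $\lambda$, it defines a surjection $\bG \to \bB$ by Lemma \ref{lem: splitting}.
We have $\bG' \to \bB$ in the same way.
Both classes $u$ and $u'$ are pullbacks of the tautological class on $\bB$,
and $\chi$ factors through $\bB$.

Define normal subgroups of $\bG'$ by
\[
  R_{0} = \Ker(\chi|_{P'}), \quad
  R_{j + 1} = R_{j}^{p} [P', R_{j}], \quad
  S_{j} = \langle g a g^{-1} a^{- \chi(g)} \mid g \in P',\ a \in R_{j} \rangle.
\]
Since $P' / R_{0} \cong \Z_{p}$, we have $P' / R_{1} \cong R_{0} / R_{1} \times \Z_{p}$.
Hence $\bG' / R_{1} = \bB$.
We have $R_{j + 1} = S_{j} R_{j}^{p}$ and $\bigcap R_{j} = 1$,
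and $R_{j} / S_{j}$ is the largest abelian quotient of $R_{j}$ on which $P'$ acts by $\chi$.

\begin{Lem} \label{lem: commutators}
Let $j \ge 1$.
Then $R_{1}$ centralizes $R_{j} / S_{j + 1}$, which is therefore abelian.
The subgroup $S_{j} / S_{j + 1}$ is killed by $p$ and centralized by $P'$.
\end{Lem}

\begin{proof}
We work modulo $S_{j + 1}$.
Then $P'$ acts on $R_{j + 1}$ by $\chi$, so $R_{0}$ centralizes $R_{j + 1}$.
Hence the commutator map $R_{0} \times R_{j} / R_{j + 1} \to R_{j + 1}$ is bimultiplicative.
Its values are killed by $p$, so they are fixed by $P'$.
As $P'$ also fixes $R_{j} / R_{j + 1}$,
the map vanishes on $R_{0}^{p} [P', R_{0}] = R_{1}$.
Now that $R_{j}$ is abelian,
the $p$-th power of $g a g^{-1} a^{- \chi(g)}$ is $g a^{p} g^{-1} a^{- p \chi(g)} = 1$.
Since $S_{j} \subset R_{j + 1}$, the last assertion follows.
\end{proof}

For $j \ge 1$, we thus have $\bB$-modules
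\[
  Q_{j} = \Hom(R_{j} / S_{j}, \mu) \subset \tilde{Q}_{j} = \Hom(R_{j} / S_{j + 1}, \mu).
\]
We view them as $\bG$-modules.
Then $\tilde{Q}_{j}^{P} = Q_{j}$.

\begin{Lem} \label{lem: injective}
The map $\tr_{Q}$ is injective for $Q = Q_{j}$ and $Q = \tilde{Q}_{j}$.
\end{Lem}

\begin{proof}
Let $\mathcal{A}$ be the abstract group of continuous automorphisms of $P'$ preserving $\chi$.
Put $Y = H^{1}(P', \F_{p})$ and $\bar{Y} = Y / \F_{p} z$.
Call an $\mathcal{A}$-subquotient of a finite direct sum of tensor powers of $Y$ \emph{tensorial}.
It is a $\bT$-module by conjugation.
We first show that
\begin{equation} \label{eq: tensorial}
  \Ext_{\bT}^{2}(N(1), \QZ) = 0 \quad \text{for tensorial } N.
\end{equation}
Filtering $Y$ by $\F_{p} z$, we may assume that $N$ is a subquotient of $\Psi(\bar{Y})$,
where $\Psi$ is a finite sum of tensor power functors, of degree $\le n$ say.
Since $P'$ is free, automorphisms of $P' / R_{1}$ lift to $P'$.
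So $\mathcal{A} \to \GL(\bar{Y})$ is surjective.
Let $N' \subset \Psi(\bar{Y})$ be $\GL(\bar{Y})$-stable,
$W \subset \bar{Y}$ finite-dimensional and $f \colon W \to \bar{Y}$ linear.
Take injections $g_{0}, \dots, g_{n} \colon W \to \bar{Y}$
whose images are independent of each other and of $f(W)$.
Then
\[
  \Psi(f) = - \sum_{\emptyset \ne S \subset \{0, \dots, n\}}
    (-1)^{\# S} \, \Psi \Bigl( f + \sum_{i \in S} g_{i} \Bigr).
\]
The maps on the right are injective, so they extend to automorphisms of $\bar{Y}$.
Hence $\Psi(f)$ sends $N' \cap \Psi(W)$ into $N'$,
and $N'$ is the value of a subfunctor of $\Psi$.
Thus $N = \Phi(\bar{Y})$ for a polynomial functor $\Phi$.
The line $\Omega z$ is a direct summand of $E(-1)$ with complement a sum of lines,
and $\Omega / \F_{p} \cong \Omega$.
So $\bar{Y}$ is a sum of lines and $\F_{p}(-1)$,
and Corollary \ref{cor: Ext} (1) gives \eqref{eq: tensorial}.

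The dual of $R_{0} / R_{1}$ is $\bar{Y}$.
The $p$-th power map and the commutator map embed the dual of $R_{j} / R_{j + 1}$
into the dual of $R_{j - 1} / R_{j}$ tensored with $\F_{p} \oplus Y$.
So $Q_{j}[p](-1)$ is tensorial.
So is $(Q_{j}[p^{i + 1}] / Q_{j}[p^{i}])(-1)$, which embeds into it.
Since $P$ is free, $H^{1}(P, Q_{j})$ has an exhaustive increasing filtration
with graded pieces $Y \tensor Q_{j}[p^{i + 1}] / Q_{j}[p^{i}]$.
With $N = \tilde{Q}_{j} / Q_{j}$, we also have an exact sequence
\[
  0 \to N \to H^{1}(P, Q_{j}) \to H^{1}(P, \tilde{Q}_{j}) \to Y \tensor N \to 0.
\]
The first map lands in $Y \tensor Q_{j}[p]$.
It is $\mathcal{A}$-equivariant, since $P$ acts through $B = P' / R_{1}$.
Hence in both cases $H^{1}(P, Q)$ is built by extensions and countable increasing unions
from modules to which \eqref{eq: tensorial} applies.
The vanishing of $\Ext^{2}$ passes to such unions,
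since the transition maps on $\Ext^{1}$ are surjective.
Now apply Proposition \ref{prop: duality}.
\end{proof}

The next lemma is the only place where the equality $c = c'$ is used.

\begin{Lem} \label{lem: first lift}
The map $\bG \to \bB$ lifts to $\bG' / S_{1}$.
\end{Lem}

\begin{proof}
Write $B = V \times \Z_{p}$ with $V = R_{0} / R_{1}$.
Since $R \Gamma(\Z_{p}, \mu) = \mu_{q}$, we have $H^{i}(B, \mu) = H^{i}(V, \mu_{q})$,
which is killed by $p$ for $i \ge 1$.
Transgression gives an exact sequence
\[
  0 \to X \to Q_{1} \to H^{2}(B, \mu) \to 0,
  \qquad X = H^{1}(P', \mu) / H^{1}(B, \mu),
\]
and an isomorphism $Q_{1}[p] \cong H^{2}(B, \mu_{p})$.
Let $\Lambda = (\bigwedge^{2} H)(-1) \subset H^{2}(B, \mu_{p})$ be the span of cup products.
The map $H^{2}(B, \mu_{p}) \to H^{2}(B, \mu)$ is surjective.
Its kernel is the image of $H^{1}(B, \mu) = \Hom(V, \mu_{p})$
under a map that restricts on $V$ to the Bockstein.
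So this kernel is a complement to $\Lambda$.
Hence $Q_{1} = X \oplus \Lambda$.
Let $o \in \Ext_{\bB}^{2}(Q_{1}, \mu)$ be the obstruction class of $\bG' / S_{1}$.
We show that its pullback to $\bG$ vanishes on both summands.

The group $\Ext_{\bB}^{2}(X, \mu)$ is killed by $q^{3}$, since $q$ kills $H^{\ast}(B, \mu)$.
By Lemma \ref{lem: injective}, it is enough for $X$ to see that
$\Ext_{\bT}^{1}(X, \QZ)$ has no $p$-torsion.
We have $H^{1}(B, \mu) = H^{1}(P', \mu)[p]$, both being the image of $H$.
So $X$ is isomorphic to the divisible module $H^{1}(P', \mu)$.
The $p$-torsion in question is then the cokernel of
$\Hom_{\bT}(X, \QZ) \to \Hom_{\bT}(X[p], \QZ)$.
Now $X[p]$ is a quotient of $\F_{p} \oplus E$,
and $\Hom_{\bT}(E, \F_{p}) = 0$ by Corollary \ref{cor: Ext} (2).
So the target is generated by the valuation, which extends to $X$.

Regard $\Lambda$ as a direct summand of $(H \tensor H)(-1)$.
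For a suitable sign, the classes $o$ and $\pm u \cup u$ in $\Ext_{\bB}^{2}(\Lambda, \mu)$
induce the same map $\Lambda \to H^{2}(B, \mu)$.
So their difference $d$ comes from $\Ext_{\bT}^{2}(\Lambda, \tau_{\le 1} R \Gamma(B, \mu))$.
The trace maps of $\bG$ and $\bG'$ agree on $\tau_{\le 1} R \Gamma(B, \mu)$,
since they agree on $H$.
Hence $d$ has the same trace on $\bG$ as on $\bG'$.
So does $u \cup u$, by $c = c'$ and Lemma \ref{lem: splitting}.
Therefore so does $o$.
But $o$ vanishes on $\bG'$.
By Lemma \ref{lem: injective}, its restriction to $\Lambda$ vanishes on $\bG$.
We conclude by Lemma \ref{lem: obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: lifting}]
We construct compatible homomorphisms $\varphi_{j} \colon \bG \to \bG' / R_{j}$
such that $\varphi_{j}$ admits some lift to $\bG' / S_{j}$.
Lemma \ref{lem: first lift} is the case $j = 1$.
Given $\varphi_{j}$, let $o \in \Ext_{\bG}^{2}(\tilde{Q}_{j}, \mu)$ be
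the obstruction to lifting it to $\bG' / S_{j + 1}$.
By assumption, it vanishes on $Q_{j} = \tilde{Q}_{j}^{P}$.
Hence $\tr_{\tilde{Q}_{j}}(o) = 0$, and $o = 0$ by Lemma \ref{lem: injective}.
Take a lift and let $\varphi_{j + 1}$ be its reduction modulo $R_{j + 1}$.

The limit is a homomorphism $\varphi \colon \bG \to \bG'$ over $\bB$.
It is continuous, since every open subgroup of $\bG'$ contains some $R_{j}$.
The map $P \to P'$ is an isomorphism on $H^{1}(\,\cdot\,, \F_{p})$ and $P'$ is free,
so it is an isomorphism.
Hence so is $\varphi$.
\end{proof}


\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm: A}]
Assume that the invariants agree.
Multiplying $\pi$ by units changes $\alpha_{\pi}$ by
$e$-th powers of arbitrary Kummer characters $G_{k} \to \mu_{p - 1}$.
So we may assume $\alpha = \alpha'$ on $\bT$.
By Proposition \ref{prop: normal form},
both $E$ and $E'$ are $\bigoplus_{r \in \Sigma} L^{r}$,
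with symbols given by $\Omega$-bilinear forms.
Write this sum as $\bigoplus_{r \in \Z_{(p)} / \Z} W_{r} \tensor_{k} L^{r}$
with finite-dimensional $k$-vector spaces $W_{r}$.
Each form amounts to perfect pairings $W_{r} \times W_{e_{1} - r} \to k$,
which are alternating when $r \equiv e_{1} - r$.
Each of $z$ and $z'$ is a non-zero vector of $W_{e_{1}}$.
Such pairings are unique up to isomorphism,
and general linear and symplectic groups are transitive on non-zero vectors.
Hence $(E, c, z) \cong (E', c', z')$, and $\bG \cong \bG'$ by Theorem \ref{thm: lifting}.
Restricting over $\Aut(\Omega / k')$ and using Proposition \ref{prop: completion},
we obtain the isomorphisms $G_{\bK(k')} \cong G_{\bK'(k')}$.

Conversely, $\bG \to \Delta$ determines $P$, the $p$-Sylow subgroup of its kernel.
Apply Proposition \ref{prop: duality} in degree $0$ to $Q = (\Z / p^{m} \Z)[\bT / U]$ with $U$ open.
It shows that for large $m$,
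the smooth part of $\Hom(H^{1}(P, \Z / p^{m} \Z), \QZ)$ is the $\bT$-module $\mu_{q}$.
This recovers $q$ and $\alpha$.
Restricting $\alpha$ along any continuous section $\Delta \to \bT$ recovers $[\alpha]$,
since characters $\Delta \to \mu_{p - 1}$ factor through $G_{k}$.
By Lemma \ref{lem: lines}, the rank of $\Hom_{\bT}(H^{1}(P, \F_{p}), \Omega)$ over $k[F^{\pm 1}]$
is the number of $r \in \Sigma$ with $e_{1} - r \in \Z$.
This is the number of integers prime to $p$ in the interval $(0, e_{1})$, which is $e$.

Finally, $\mu_{q} \subset K^{\tame}$ forces $q / p$ to divide $e$.
Let such $e$ and $q$ and a character $\beta \colon G_{k} \to (\Z / q \Z)^{\times}$ be given.
Put $K_{0} = W(k)[1 / p]$.
In $\Gal(K_{0}^{\mathrm{ur}}(\mu_{q}) / K_{0}) = G_{k} \times (\Z / q \Z)^{\times}$,
consider the pairs $(\sigma, a)$ such that $a$ and $\beta(\sigma)$ have the same $p$-primary part.
Their fixed field $K_{1}$ is totally ramified of degree $q / p$ over $K_{0}$.
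Let $\pi_{1}$ be a prime element of $K_{1}$,
and put $K = K_{1}(\pi)$ with $\pi^{e p / q} = [t] \pi_{1}$ and $t \in k^{\times}$.
Then $K^{\tame}$ is obtained from $K_{1}^{\tame}$ by successively adjoining
$p$-th roots of elements whose values are not divisible by $p$.
By Kummer theory, the unit $\zeta_{q}$ does not become a $p$-th power.
So $K$ has invariants $e$ and $q$, and $\alpha_{\pi}$ has the right $p$-primary part.
The character $\alpha_{\pi} \bmod p$ is the Kummer character of the residue class of $- p / \pi^{e}$.
As $k$ is perfect, it can be made arbitrary by the choice of $t$.
\end{proof}


\section{Extensions of polynomial functors by the additive group} \label{sec: Ext}

In this section, we prove Theorem \ref{thm: Ext}.
The field $K$ plays no role.

\subsection{Tensor powers}

The category of $\Delta$-modules is the category of abelian sheaves for the dominant topology
(\cite{JR10}, \cite[\S 4]{Suz22}), and $\Omega$ corresponds to $\mathbf{G}_{a}$.
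We use two results of Suzuki (\cite[Proposition 4.3.3 (7), (8)]{Suz22}), valid for all perfect $k$.
First, $H^{i}(\Delta, \Omega) = 0$ for $i \ge 1$.
Second, $\Ext_{\Delta}^{i}(\Omega, \Omega)$ is $\Ext^{i}(\mathbf{G}_{a}, \mathbf{G}_{a})$
in the category of commutative affine quasi-algebraic groups over $k$.
By \cite[\S 8]{Ser60} and Galois descent,
the latter is $k[F^{\pm 1}]$ for $i = 0$,
is free of rank one on the class of the Witt vectors of length two for $i = 1$,
and vanishes for $i \ge 2$.
In particular, multiplication by $p$ on extensions gives a bijection
$\Ext_{\Delta}^{1}(\Omega, \Omega) \to \Hom_{\Delta}(\Omega, \Omega)$.
The change of rings sequence
\[
  \cdots \to \Ext_{\Delta / p}^{i} \to \Ext_{\Delta}^{i}
  \to \Ext_{\Delta / p}^{i - 1} \to \Ext_{\Delta / p}^{i + 1} \to \cdots
\]
then shows that $\Ext_{\Delta / p}^{i}(\Omega, \Omega) = 0$ for $i \ge 1$.

\begin{Lem} \label{lem: tensor powers}
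We have $\Ext_{\Delta / p}^{i}(\Omega^{\tensor n}, \Omega) = 0$ for $i \ge 1$.
The monomials $x_{1}^{p^{j_{1}}} \cdots x_{n}^{p^{j_{n}}}$ with $j_{1}, \dots, j_{n} \in \Z$
form a $k$-basis of $\Hom_{\Delta}(\Omega^{\tensor n}, \Omega)$.
\end{Lem}

\begin{proof}
We use induction on $n$, for all $k$ at once.
The cases $n = 0, 1$ are the above.
By the case $n = 1$ over all $k'$,
the derived internal Hom from $\Omega$ to $\Omega$ is $\Omega[F^{\pm 1}]$.
As a module, this is isomorphic to the polynomial ring $\Omega[t]$.
Hence, with $N = \Omega^{\tensor (n - 1)}$,
\[
  \Ext_{\Delta / p}^{i}(\Omega^{\tensor n}, \Omega) \cong \Ext_{\Delta / p}^{i}(N, \Omega[t]).
\]
The module $N$ is generated by one tensor with algebraically independent entries.
So $\Hom_{\Delta}(N, \,\cdot\,)$ commutes with direct sums, which settles $i = 0$.

Let $\Delta'$ be the stabilizer of a transcendental element,
so that $\Delta / \Delta' = \Omega \setminus \bar{k}$.
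Let $C$ be the module of smooth maps $\Delta / \Delta' \to \Omega$.
The higher internal Ext modules from $\F_{p}[\Delta / \Delta']$ to $\Omega$ vanish by the case $n = 0$.
Hence $\Ext_{\Delta / p}^{i}(N, C) = \Ext_{\Delta' / p}^{i}(N, \Omega)$,
which is zero for $i \ge 1$ by induction.
It is thus enough to split the inclusion $\Omega[t] \subset C$.
An element of $C$ fixed by $\Aut(\Omega / k')$ agrees,
on the elements transcendental over $k'$,
with a unique element of the perfection of $k'(t)$.
Expand this at $t = \infty$ and keep the terms with exponents in $\Z_{\ge 0}$.
This is an equivariant retraction.
\end{proof}


\subsection{Polynomial functors}

\begin{Lem} \label{lem: exact}
The functor $\Phi \mapsto \Hom_{\Delta}(\Phi(\Omega), \Omega)$ is exact on polynomial functors.
\end{Lem}

\begin{proof}
Let $\Xi_{n}(W)$ be the space of equivariant maps $\Hom(W, \Omega) \to \Omega$
with vanishing $(n + 1)$-fold differences.
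If $\Phi$ has degree $\le n$, then
$\Hom_{\Delta}(\Phi(\Omega), \Omega)$ is the group of natural transformations $\Phi \to \Xi_{n}$.

Let $x_{i}$ be coordinates on $\Hom(W, \Omega)$ and $x_{i j} = x_{i}^{p^{j}}$ for $j \in \Z$.
We claim that $\Xi_{n}(W)$ has as a $k$-basis the monomials
\begin{equation} \label{eq: monomials}
  \prod x_{i j}^{a_{i j}}, \qquad 0 \le a_{i j} < p, \quad \sum a_{i j} \le n.
\end{equation}
Indeed, the $n$-fold difference of $f \in \Xi_{n}(W)$ is symmetric and multi-additive.
By Lemma \ref{lem: tensor powers}, it is a symmetric multilinear form in the $x_{i j}$.
It vanishes when $p$ arguments coincide, since the $p$-th power of a difference operator is zero.
Hence its coefficients vanish when $p$ indices coincide.
So it is the $n$-fold difference of a combination of the monomials \eqref{eq: monomials},
and the claim follows by induction on $n$.

Thus $\Xi_{n}$ is a direct sum of copies of functors $\Theta_{d}$ for $d \in \Z[1 / p]$,
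where $\Theta_{d}(W)$ is the $\F_{p}$-span of the monomials \eqref{eq: monomials}
with $\sum a_{i j} p^{j} = d$.
A functor of degree $\le n$ is generated by its value on $\F_{p}^{n}$.
It is therefore enough to extend any map $\Phi' \to \Theta_{d}$
from a subfunctor $\Phi' \subset \Phi$ to $\Phi$.

Let $\Theta^{m}(W)$ be the space of all maps $\Hom(W, \F_{p^{m}}) \to \F_{p^{m}}$.
The functor $\Theta^{m}$ is injective,
since it represents $\Phi \mapsto \Hom(\Phi(\F_{p^{m}}), \F_{p^{m}})$.
So is its eigenspace $\Theta_{d}^{m}$ of weight $d$ for the action of $\F_{p^{m}}^{\times}$.
The part of degree $\le n$ of $\Theta_{d}^{m}$ has as an $\F_{p^{m}}$-basis
the monomials \eqref{eq: monomials} with $j \in \Z / m \Z$ and
$\sum a_{i j} p^{j} \equiv d \bmod (p^{m} - 1)$.
Let $m$ be large in terms of $n$ and $d$.
At most $n$ carries bring such a sum to the base $p$ expansion of $d$, read modulo $m$.
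So all indices $j$ that occur lie within distance $n$ of a digit of $d$.
They lift uniquely to nearby integers, and then $\sum a_{i j} p^{j} = d$.
Hence this part is $\F_{p^{m}} \tensor \Theta_{d}$.
Now extend the given map to $\Phi \to \Theta_{d}^{m}$.
It lands in $\F_{p^{m}} \tensor \Theta_{d}$,
and we compose it with a linear retraction $\F_{p^{m}} \to \F_{p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: Ext}]
Write $h^{i}(\Phi) = \Ext_{\Delta / p}^{i}(\Phi(\Omega), \Omega)$.
We use induction on the degree $n$, and for fixed $n$ on $i \ge 1$.
The $n$-fold difference gives a map to $\Phi$ from the functor
$\Psi(W) = \Phi(\F_{p}^{n}) \tensor W^{\tensor n}$,
whose cokernel has degree $< n$ (and is zero if $n = 0$).
Let $\Phi'$ be its image and $\Phi''$ its kernel.
By induction on $n$, the group $h^{i}(\Phi)$ embeds into $h^{i}(\Phi')$.
By Lemma \ref{lem: tensor powers},
$h^{i}(\Phi')$ is the cokernel of $h^{i - 1}(\Psi) \to h^{i - 1}(\Phi'')$.
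This vanishes by Lemma \ref{lem: exact} if $i = 1$, and by induction on $i$ otherwise.
\end{proof}


\section{Countable residue fields} \label{sec: countable}

\subsection{Generic extensions}

In this subsection, we fix a countably based profinite group $T$ with $\mathrm{cd}_{p} \, T \le 1$,
a power $q \ge p$ of $p$ and a character $\alpha \colon T \to (\Z / q \Z)^{\times}$.
Then $\Ext_{T / p}^{2} = 0$,
and $\QZ$ has injective dimension $\le 1$ among $p$-primary torsion $T$-modules.

By an \emph{extension} we mean a countably based profinite extension $\bB$ of $T$
by a pro-$p$ group $B$,
with a character $\chi \colon \bB \to \Z_{p}^{\times}$ lifting $\alpha$
such that $\chi(B) = 1 + q \Z_{p}$.
Morphisms are homomorphisms over $T$ preserving $\chi$.
We put $\mu = \QZ(\chi)$.
A \emph{trace} on $\bB$ is a morphism $t \colon R \Gamma(B, \mu) \to \QZ[-1]$
in the derived category of $T$-modules.
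Traces push forward along morphisms.

Let $G$ be an extension with free kernel $P$ and a trace $t$.
Put $H = H^{1}(P, \mu_{p})$ and $E = \Ker(t \colon H \to \F_{p})$.
We define $c \in \Ext_{T / p}^{1}(E \tensor E, \mu_{p})$ as in Section \ref{sec: symbol}.

\begin{Def} \label{def: generic}
We say that $(G, t)$ is \emph{generic} if the following hold.
\begin{enumerate}
\item
$E \ne H$, and $E$ is injective among $T$-modules killed by $p$.
\item
Let $E_{0} \subset E$ be a finite submodule and $N$ a simple $T$-module killed by $p$.
Let a class in $\Ext_{T / p}^{1}(E_{0} \tensor N, \mu_{p})$ and
a skew-symmetric class in $\Ext_{T / p}^{1}(N \tensor N, \mu_{p})$ be given.
Then there is an embedding $f \colon N \to E$ with $f(N) \cap E_{0} = 0$
such that $c(\,\cdot\,, f)$ and $c(f, f)$ are the given classes.
\end{enumerate}
\end{Def}

\begin{Thm} \label{thm: uniqueness}
Any two generic extensions are isomorphic.
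\end{Thm}

Call an extension $\bB$ \emph{small} if $\Ker(\chi|_{B})$ is finite.
In the next two lemmas, $(G, t)$ is generic,
$g \colon G \to \bB$ is a surjection onto a small extension,
$Z$ is a simple $T$-module killed by $p$, and $N = \Hom(Z, \mu_{p})$.

\begin{Lem} \label{lem: split}
Any trace $t_{1}$ on $Z \rtimes \bB$ lying over $g_{\ast} t$ is the pushforward of $t$
by a surjection $G \to Z \rtimes \bB$ lifting $g$.
\end{Lem}

\begin{proof}
The module $N_{0} = H^{1}(B, \mu_{p})$ is finite.
Take $u_{0} \in \Ext_{\bB / p}^{1}(N_{0}, \mu_{p})$ inducing its identity,
and let $u_{Z} \in \Ext^{1}(N, \mu_{p})$ be the tautological class on $Z \rtimes \bB$.
The classes $u_{Z}$, $u_{0} \cup u_{Z}$ and $u_{Z} \cup u_{Z}$ give a morphism
\[
  R \Gamma(B, \mu) \oplus N[-1] \oplus
  \bigl( N_{0} \tensor N \oplus {\textstyle \bigwedge^{2}} N \bigr)(-1)[-2]
  \to R \Gamma(Z \times B, \mu).
\]
Its cone lies in degrees $\ge 3$,
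since $H^{1}(Z, \mu) = N$ and $H^{2}(Z, \mu) = (\bigwedge^{2} N)(-1)$.
So a trace lying over $g_{\ast} t$ is determined by its values on these three classes.
A lift of $g$ is a cocycle, with class $u \in \Ext_{G / p}^{1}(N, \mu_{p})$.
It is surjective if $(u_{0}, u)$ embeds $N_{0} \oplus N$ into $H$.
We thus have to find such a $u$ with prescribed $t(u)$, $t(u_{0} \cup u)$ and $t(u \cup u)$.

By (1), there is $w \in H^{1}(G, \mu_{p})$ with $t(w) = 1$.
Normalize $u_{E}$ by $t(u_{E} \cup w) = 0$ as in Lemma \ref{lem: splitting}.
Then classes $u$ correspond to triples
\[
  (\delta, a, f) \in \Ext_{T / p}^{1}(N, \mu_{p}) \oplus \Hom_{T}(N, \F_{p}) \oplus \Hom_{T}(N, E),
\]
and similarly $g^{\ast} u_{0} = (\delta_{0}, a_{0}, f_{0})$.
We have $t(u) = a$ and
\[
  t(u_{0} \cup u) = c(f_{0}, f) \pm \delta_{0} \tensor a \pm a_{0} \tensor \delta,
\]
with the same formula for $t(u \cup u)$.
Take $a$ as prescribed.
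The map $(a_{0}, f_{0})$ is injective, so $a_{0}$ embeds $\Ker(f_{0})$ into $\F_{p}$.
Hence we can choose $\delta$ so that $t(u_{0} \cup u)$ is as prescribed on $\Ker(f_{0}) \tensor N$.
The value then required of $c(f_{0}, f)$ comes from $f_{0}(N_{0}) \tensor N$.
So (2) with $E_{0} = f_{0}(N_{0})$ provides $f$.
\end{proof}

\begin{Lem} \label{lem: extension}
Let $\bB_{1} \to \bB$ be any surjection of extensions with kernel $Z$.
Any trace $t_{1}$ on $\bB_{1}$ lying over $g_{\ast} t$ is the pushforward of $t$
by a surjection $G \to \bB_{1}$ lifting $g$.
\end{Lem}

\begin{proof}
The obstruction class $o \in \Ext_{\bB}^{2}(N, \mu)$ vanishes on $\bB_{1}$.
Since $g_{\ast} t$ comes from $\bB_{1}$, we get $t(g^{\ast} o) = 0$.
By (1), $t$ is injective on $\Ext_{G}^{2}(N, \mu) = \Ext_{T / p}^{1}(N, H)$.
So $g$ has a lift $g_{1}$.
If $g_{1}$ is not surjective, its image is a complement to $Z$,
and Lemma \ref{lem: split} applies.

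Assume that $g_{1}$ is surjective.
Put $\bB_{2} = \bB_{1} \times_{\bB} \bB_{1}$,
which is $Z \rtimes \bB_{1}$ via the first projection.
Let $C$ be the cone of the difference map
$R \Gamma(B, \mu) \to R \Gamma(B_{1}, \mu)^{\oplus 2}$.
The pair $(g_{1 \ast} t, t_{1})$ extends to $C$.
The cone of $C \to R \Gamma(B_{2}, \mu)$ is the cone of the inflation
\[
  R \Gamma(B, \tau_{\ge 1} R \Gamma(Z, \mu)) \to R \Gamma(B_{1}, \tau_{\ge 1} R \Gamma(Z, \mu)).
\]
This is bijective on $H^{1}$.
It is injective on $H^{2}$, being so on $H^{1}(B, N)$ and on $H^{0}(B, H^{2}(Z, \mu))$.
So its cone lies in degrees $\ge 2$ and has no non-zero morphism to $\QZ$.
Hence there is a trace on $\bB_{2}$ whose two projections are $g_{1 \ast} t$ and $t_{1}$.
Realize it by a surjection $G \to \bB_{2}$ using Lemma \ref{lem: split},
and compose with the second projection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: uniqueness}]
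Let $G$ and $G'$ be generic.
Both surject onto the small extension $T \times_{(\Z / q \Z)^{\times}} \Z_{p}^{\times}$.
Its only trace is zero, since here $R \Gamma(B, \mu) = \mu_{q}$.
Suppose that $G \to \bB \gets G'$ are surjections onto a small extension inducing the same trace.
Any small quotient $\bB_{1}$ of $G'$ dominating $\bB$ is reached from $\bB$
in finitely many steps with simple kernels.
By Lemma \ref{lem: extension}, $G$ surjects onto $\bB_{1}$ over $\bB$ with the same trace as $G'$.
Each of $G$ and $G'$ is the inverse limit of a sequence of small quotients.
Exchanging their roles alternately, we obtain an isomorphism in the limit.
\end{proof}


\subsection{Galois groups are generic}

Theorem \ref{thm: B} follows from Theorem \ref{thm: uniqueness} and the next proposition.

\begin{Prop} \label{prop: generic}
Let $k$ be countably infinite.
With the trace given by the valuation, $G_{K}$ is a generic extension of $T_{K}$.
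If $\mu_{p} \subset K$, then $G_{K}(p)$ is a generic extension of $G_{k}(p)$.
\end{Prop}

\begin{proof}
The group $G_{K}$ is countably based by Krasner's lemma.
Put $T = T_{K}$.
Comparing graded pieces shows that the module $E$ of $G_{K}$ consists of
the invariants of $\Ker(\bT \to T)$ in the module $E$ of $\bG$.
Inflation from $T$ to $\bT$ is injective on $\Ext^{1}$.
So Proposition \ref{prop: normal form} gives
$E \cong \bigoplus_{r \in \Sigma} \bar{k} \pi^{r}$ with $c = \partial \circ b$.
Condition (1) follows from the additive Hilbert 90.

As $e_{1} / 2 \notin \Sigma$, we have $E = E_{-} \oplus E_{+}$
according as $r < e_{1} / 2$ or $r > e_{1} / 2$.
Both summands are isotropic.
Let $D \subset E_{\mp}$ be a finite submodule.
The space $V_{\pm} = \Hom(N, E_{\pm})^{I}$ is the group of geometric points of a vector group over $k$.
We claim that
\begin{equation} \label{eq: linear}
  V_{\pm}(k) = \Hom_{T}(N, E_{\pm}) \to \Ext_{T / p}^{1}(D \tensor N, \mu_{p}),
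  \qquad f \mapsto c(\,\cdot\,, f)
\end{equation}
is surjective, with infinite kernel if $V_{\pm} \ne 0$.
The target is $H^{1}(k, A)$ with $A = \Hom(D \tensor N, \mu_{p})^{I}$.
The form $b$ gives a linear map $V_{\pm} \to A \tensor \mathbf{G}_{a}$.
Pulling back $\wp$, we obtain an extension $0 \to A \to \tilde{V} \to V_{\pm} \to 0$,
whose connecting map is \eqref{eq: linear}.
A non-zero character of $A$ is a non-zero element of
$(D \tensor N)(-1)^{I} \subset (E_{\mp} \tensor N)(-1)^{I}$.
The latter space is dual to $V_{\pm}$ by $b$,
so the character gives a non-zero linear form $\ell$ on $V_{\pm}$.
The covering $\wp(s) = \ell$ is geometrically connected.
Hence $\tilde{V}$ is a smooth connected unipotent group.
As $k$ is perfect, $H^{1}(k, \tilde{V}) = 0$ and $\tilde{V}$ is an affine space.
This proves the claim.

Now we check (2).
Since $\Ext_{T / p}^{2} = 0$, we may enlarge $E_{0}$ to $D_{-} \oplus D_{+}$
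with $D_{\pm} \subset E_{\pm}$.
Every element of $\Z_{(p)} \cap (0, 1]$ is a power of $p$ times an element of $\Sigma$,
and the set of characters of $I$ in $N \tensor \bar{k}$ is stable under $p$-th powers.
So $V_{-}$ or $V_{+}$ is non-zero, say $V_{-}$; the other case is symmetric.
By the claim, there is $f_{-} \colon N \to E_{-}$ with the prescribed pairing against $D_{+}$
and with image not contained in $D_{-}$.
As $N$ is simple, $f_{-}$ is injective and its image meets $D_{-}$ trivially.
Apply the claim again with $D = D_{-} \oplus f_{-}(N)$.
We get $f_{+} \colon N \to E_{+}$ with the prescribed pairing against $D_{-}$
such that $c(f_{-}, f_{+})$ is half of the given skew-symmetric class.
Then $f = f_{-} + f_{+}$ is as required.

Assume $\mu_{p} \subset K$.
Let $K_{1}$ be the maximal unramified $p$-extension of $K$.
It contains $\mu_{q}$.
Its Brauer group has no $p$-torsion, so $G_{K_{1}}(p)$ is free.
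The group $\Gal(K^{\tame} / K_{1})$ has no higher cohomology with coefficients in $\F_{p}$.
Hence the module $E$ of $G_{K}(p)$ consists of its invariants in the module $E$ of $G_{K}$,
and inflation from $G_{k}(p)$ to $T$ is bijective on $\Ext^{1}$ of modules killed by $p$.
So (1) and (2) are inherited from $G_{K}$.
\end{proof}


\subsection{The presentation}

\begin{proof}[Proof of Theorem \ref{thm: C}]
Let $G$ be the group given by the presentation and $T = G_{k}(p)$.
By Theorem \ref{thm: uniqueness} and Proposition \ref{prop: generic},
it is enough to make $G$ into a generic extension of $T$.
Write the relations as $\sigma_{i} y \sigma_{i}^{-1} = y^{a_{i}} c_{i}$.

The free pro-$p$ group on the $\sigma_{i}$ and the $x_{w}$ is $P_{1} \rtimes T$,
where $P_{1}$ is free and $H^{1}(P_{1}, \F_{p}) = \bigoplus_{w} C(T, \F_{p})$.
The $c_{i}$ lie in the Frattini subgroup of $P_{1}$ and converge to $1$.
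Let $P$ be the free pro-$p$ product of $P_{1}$ and $y^{\Z_{p}}$.
Extend the action of $\sigma_{i}$ to $P$ by $y \mapsto y^{a_{i}} c_{i}$.
For a $T$-stable open normal subgroup $U \subset P_{1}$,
consider the quotients of $(P_{1} / U) \ast y^{\Z_{p}}$ by its iterated Frattini subgroups.
On each of them, almost all $\sigma_{i}$ act trivially,
and the $\sigma_{i}$ generate a $p$-group, since they do so on the Frattini quotient.
These quotients of $P$ are cofinal.
Hence $T$ acts continuously on $P$, and $G = P \rtimes T$.

Define $\chi$ by $\chi(\sigma_{i}) = a_{i}$, $\chi(x_{w}) = n_{w}$ and $\chi(y) = 1$.
A cocycle $P \to \mu$ vanishes on $g h g^{-1} h^{- \chi(g)}$ whenever $\chi(h) = 1$,
and hence on $c_{i}$.
So evaluation at $y$ is a $T$-invariant map $H^{1}(P, \mu) \to \QZ$.
We take it as the trace.
Then $E = \bigoplus_{w} C(T, \F_{p})$, so (1) holds.

In (2), we have $N = \F_{p}$ as $T$ is a pro-$p$ group, and the skew-symmetric class is zero.
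We may assume that $E_{0} = \bigoplus_{w \in S} C(T / U, \F_{p})$,
where $U \subset T$ is open normal and
$S \subset \mathcal{W}$ is finite and stable under deleting the first letter.
Let $\epsilon_{w} \in E_{0}^{\ast}$ be evaluation at $x_{w}$.
An element $f \in E^{T}$ is a finitely supported family of values $f_{w} = f(x_{w}) \in \F_{p}$.
The cup product defining $c(\,\cdot\,, f) \in H^{1}(T, E_{0}^{\ast})$ is, up to sign,
the obstruction to lifting $P \to E_{0}^{\ast} \times \F_{p}$ equivariantly
to the Heisenberg extension by $E_{0}^{\ast}$.
Lift it equivariantly on $P_{1}$ and send $y$ to $1$.
The trace of the obstruction is then the cocycle sending $\sigma_{i}$ to the image of $c_{i}$.
The Heisenberg group has exponent $p$, so this cocycle is
\[
  \sigma_{i} \mapsto
  \pm \sum_{\gamma, w}
    \bigl( f_{(i, \gamma) w} \cdot \gamma \epsilon_{w} - f_{w} \cdot \epsilon_{(i, \gamma) w} \bigr).
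\]
If $f$ is supported outside $S$, the second terms vanish.
Each coset of $U$ contains infinitely many $\gamma \in \Gamma$.
So for each $i$, the elements $\gamma \epsilon_{w}$ with $w \in S$ and $(i, \gamma) w \notin S$
span $E_{0}^{\ast}$.
Hence every cocycle is obtained from some $f$ supported outside $S$.
Changing $f$ at one word that is longer than all words of $S$ by at least two letters
does not change the cocycle.
So we can also arrange $f \notin E_{0}$.
This proves (2).
\end{proof}


\end{document}
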